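\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Alg}[thm]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\un}{\underline{n}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{Minimal decompositions of ternary forms in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
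\subjclass[2020]{Primary 14N07; Secondary 14Q20, 14N10, 65H14}
\keywords{Waring decomposition, Secant varieties, Veronese surface, Homotopy continuation}

\begin{abstract}
We give a randomized algorithm that writes a general ternary form of any degree $d\geq 5$ as a sum of the minimal number $\lceil (d+1)(d+2)/6\rceil$ of powers of linear forms, to any prescribed precision and in expected polynomial time. When the minimal decompositions are finitely many the algorithm draws one of them almost uniformly, although their number is exponential in $d^2$. Furthermore, it approximates every ternary form, general or not, with the same number of powers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $F\in\C[X_0,X_1,X_2]_d$ be a ternary form of degree $d\geq 5$. A \textit{decomposition} of $F$ in $h$ powers is an expression
\begin{equation}\label{dec}
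F=\lambda_1L_1^d+\dots+\lambda_hL_h^d
\end{equation}
with $L_i$ linear forms and $\lambda_i\in\C$. The least such $h$ is the \textit{rank} of $F$. By \cite{AH95} a general $F$ has rank
$$h(d)=\left\lceil\frac{(d+1)(d+2)}{6}\right\rceil .$$
Its decompositions in $h(d)$ powers are finitely many if $3\nmid d$, and move in a surface if $3\mid d$. This is an existence statement, and it gives no way of finding a decomposition.

Explicit constructions are known in small degree. The case of quintics goes back to Hilbert \cite{Hi88}, and the degrees up to eight are treated in \cite{RS00}. Laface, Massarenti and Rischter \cite{LMR21} gave algorithms for general quintics, sextics and septics, each based on geometry special to that degree. In arbitrary degree, catalecticants \cite{IK99} and Koszul flattenings \cite{OO13} run in polynomial time but stop at rank $d^2/8+O(d)$, while $h(d)\sim d^2/6$. Moment matrix extension \cite{BCMT10}, \cite{BT20} applies to all forms, but it leads to a nonlinear system which is known to be tractable only in restricted ranges \cite{SLK25}. Homotopy continuation works well in small cases \cite{BDHM17}, \cite{HOOS19}, with no bound on its running time. The solutions of Smale's 17th problem \cite{BP11}, \cite{Lai17} do not supply such a bound, since they concern systems all of whose coefficients are random. To our knowledge, no polynomial time algorithm for general ternary forms was known in any infinite set of degrees.

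Our main result provides one in all degrees. Time is measured in bit operations.

\begin{thm}\label{main}
There are dense Zariski open subsets $U_d\subset\C[X_0,X_1,X_2]_d$, for $d\geq 5$, and randomized algorithms performing the following tasks. The input is a form $F$ of degree $d$ with coefficients in $\Q(\sqrt{-1})$ and an integer $p\geq 1$. The expected running time is polynomial in $d$, $p$ and the bit size of $F$.
\begin{itemize}
\item[(i)] If $F\in U_d$, compute with error at most $2^{-p}$ the $\lambda_i$ and $L_i$ of an exact decomposition of $F$ in $h(d)$ powers.
\item[(ii)] If $F\in U_d$ and $3\nmid d$, do the same for a decomposition whose distribution is within total variation distance $\eta$ of the uniform distribution on all minimal decompositions. Here the time is also polynomial in $1/\eta$.
\item[(iii)] For arbitrary $F$, compute $\lambda_i$ and $L_i$ over $\Q(\sqrt{-1})$ such that all coefficients of $F-\sum_{i=1}^{h(d)}\lambda_iL_i^d$ have absolute value at most $2^{-p}$.
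\end{itemize}
\end{thm}

We explain the main idea. In Section \ref{rows} we degenerate the Veronese surface to a chain of $d$ rational normal scrolls. On the chain, suitable targets have explicit decompositions indexed by combinatorial objects which we call \textit{diagrams}. We draw a diagram at random and follow the corresponding decomposition to $F$ along a single path.

The difficulty is to bound the cost of this path. When $F$ moves on a line its decompositions describe a branched cover of exponential degree, and we need the number of branch points \textit{per sheet} to be polynomial. So we have to compare two exponentially large enumerative invariants up to a polynomial factor. In Section \ref{deg} we prove that the degeneration loses no decomposition, and that it also bounds the number of decompositions over a line for which one of the points lies on a given line of the plane. The proof compares Hilbert functions, and avoids any classification of limits of decompositions. In Section \ref{count} we compare the two resulting sums over diagrams. In Section \ref{path} we show that this comparison controls both the number of steps and the working precision.

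Along the way we find that the number $\nu_d$ of minimal decompositions of a general form, with one linear form prescribed if $3\mid d$, is the number of diagrams. It satisfies $\log_2\nu_d=d^2/6+O(d\log d)$, and its first values are the following:
\begin{center}
\begin{tabular}{c|c|c|c|c|c|c|c}
$d$ & 5 & 6 & 7 & 8 & 9 & 10 & 11\\
\hline
$h(d)$ & 7 & 10 & 12 & 15 & 19 & 22 & 26\\
\hline
$\nu_d$ & 1 & 2 & 5 & 16 & 77 & 320 & 2016
\end{tabular}
\end{center}
For $d\leq 8$ these are the known numbers \cite{RS00}, \cite{LMR21}, and for $d=10,11$ they are the numbers found numerically in \cite{HOOS19}.

Some of our ingredients have a history. Toric degenerations give lower bounds for dimensions and degrees of secant varieties in \cite{SS06}, \cite{Dr08}, \cite{CDM09}, \cite{Po10}, whereas the main point here is the upper bound. The chain of scrolls is the degeneration behind floor diagrams \cite{BM07}. Our start systems are of linear product type \cite{MS87}, and the idea of following a uniformly random start solution comes from \cite{BP11}.

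We make no attempt to optimize the exponent of the running time, and the proof gives a large one. We also do not address the recovery of shorter decompositions of special forms, nor forms in more variables.

\subsection*{Organization of the paper}
Section \ref{rows} sets up the equations, their degeneration and the diagrams. Section \ref{deg} contains the degree bounds, and Section \ref{count} the combinatorial estimate. Section \ref{path} deals with path following for an arbitrary polynomial map. In Section \ref{alg} we state the algorithm and prove Theorem \ref{main}.

\section{Scrolls and diagrams}\label{rows}
Write
$$F=\sum_{\alpha+j\leq d}\frac{d!}{\alpha!\,j!\,(d-\alpha-j)!}\,F_{\alpha,j}\,X_0^{d-\alpha-j}X_1^\alpha X_2^j .$$
For $L_i=X_0+x_iX_1+y_iX_2$, equation (\ref{dec}) reads $F_{\alpha,j}=\sum_i\lambda_ix_i^\alpha y_i^j$. If $3\mid d$ we discard the equation for $F_{d,0}$, which can be satisfied afterwards by adding a multiple of $X_1^d$. The remaining equations are arranged in \textit{rows} $j=0,\dots,d$ of lengths
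$$n_j=d+1-j\quad(1\leq j\leq d),\qquad n_0=\begin{cases}d+1&\text{if }3\nmid d,\\ d&\text{if }3\mid d.\end{cases}$$
Set $\un=(n_0,\dots,n_d)$ and $n_{-1}=n_{d+1}=0$. Then
\begin{equation}\label{concave}
n_{j-1}+n_{j+1}\leq 2n_j\qquad(0\leq j\leq d).
\end{equation}
The number of equations is $N=\sum_j n_j=3r$, where $r=h(d)$ if $3\nmid d$ and $r=h(d)-1$ if $3\mid d$. With $v_j(x)=(1,x,\dots,x^{n_j-1})$, our task is to invert the map
$$\Phi:\C^{3r}\rightarrow\C^N=\bigoplus_{j=0}^d\C^{n_j},\qquad \Phi_j(\lambda,x,y)=\sum_{i=1}^r\lambda_iy_i^jv_j(x_i).$$

\begin{Definition}
A \textit{placement} is a map $e:\{1,\dots,r\}\rightarrow\{1,\dots,d\}$. We say that $i$ \textit{touches} the rows $e(i)-1$ and $e(i)$, and we denote by $I_j$ the set of indices touching row $j$. Set $m_j=n_j-|I_j|$, so that $\sum_jm_j=r$. The placement is \textit{admissible} if $m_j\geq 0$ for all $j$. In the $3r$ variables $x_i$ and $w_{ij}$, with $i\in I_j$, define
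$$\Phi^e:\C^{3r}\rightarrow\C^N,\qquad\Phi^e_j(x,w)=\sum_{i\in I_j}w_{ij}v_j(x_i).$$
\end{Definition}

Thus $\Phi^e$ parametrizes a join of scrolls, the $i$-th of which lies in the two rows touched by $i$.

\begin{Definition}
Let $\Psi$ be one of the maps $\Phi,\Phi^e$, and $\iota\in\{0,1\}$. Let $X$ be the source of $\Psi$ if $\iota=0$, and the hyperplane $\{x_1=\xi\}$, with $\xi$ general, if $\iota=1$. The closure $Y$ of $\Psi(X)$ is a cone. We set
$$\delta_\iota(\Psi)=[\C(X):\C(Y)]\cdot\deg Y$$
if $\dim Y=\dim X$, and $\delta_\iota(\Psi)=0$ otherwise.
\end{Definition}

So $\delta_0(\Psi)$ is the degree of $\Psi$, and $\delta_1(\Psi)$ is the number of points with $x_1=\xi$ that are mapped to a general line. We call a value of a dominant map $\C^N\rightarrow\C^N$ of degree $D$ \textit{good} if it has exactly $D$ preimages and the Jacobian is invertible at each of them.

\subsection{Secant bundles}
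Fix $e$ and $\iota$. Let $\cT$ be $(\PP^1)^r$ if $\iota=0$, and its divisor $\{x_1=\xi\}$ if $\iota=1$. Let $f_i$ be the pull-back of the class of a point in the $i$-th factor, and $H_j=\sum_{i\in I_j}f_i$. Consider the divisor $Z_j=\sum_{i\in I_j}x_i$ on $\PP^1$, and the vector bundle $E_j$ on $\cT$ with fibers $H^0(\cO_{Z_j}(n_j-1))^*$. The universal divisor has class $\cO(|I_j|)\boxtimes\cO(H_j)$. Pushing forward its ideal sequence and dualizing we get
\begin{align}
0\rightarrow E_j\rightarrow\cO^{n_j}\rightarrow\cO(H_j)^{m_j}\rightarrow 0&\qquad\text{if }m_j\geq 0,\label{seq1}\\
0\rightarrow\cO(H_j)^{-m_j}\rightarrow E_j\rightarrow\cO^{n_j}\rightarrow 0&\qquad\text{if }m_j<0.\label{seq2}
\end{align}
Set $E=\bigoplus_jE_j$. The bundle $\PP(E)$ of lines in $E$ has dimension $N-\iota-1$, and we denote by $\zeta$ the class of $\cO_{\PP(E)}(1)$.

Let $\Delta\subset\cT$ be the union of the divisors $\{x_i=\infty\}$ and $\{x_i=x_{i'}\}$. Outside $\Delta$ a point of $E_j$ is a combination $\sum_{i\in I_j}w_{ij}\,\mathrm{ev}_{x_i}$ of evaluations, and in these coordinates the natural map $E\rightarrow\C^N$ is $\Phi^e$. If $e$ is admissible then $E$ is a subbundle of $\cO^N$. Hence $\zeta$ is base point free, and (\ref{seq1}) gives
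\begin{equation}\label{int}
\delta_\iota(\Phi^e)=\zeta^{N-\iota-1}=\int_{(\PP^1)^r}f_1^{\iota}\prod_{j=0}^d(1+H_j)^{m_j}.
\end{equation}

\subsection{Diagrams}
\begin{Definition}
A \textit{profile} of type $\un'\in\Z^{d+1}$ is a sequence of pairs of nonnegative integers $(a_j,b_j)$, for $0\leq j\leq d$, with $b_0=a_d=0$ and
\begin{equation}\label{profile}
n'_j=2(a_j+b_j)+a_{j-1}+b_{j+1},
\end{equation}
where $a_{-1}=b_{d+1}=0$. A \textit{diagram} is a profile together with, for each $j$, a word with $a_j$ letters $\uparrow$ and $b_j$ letters $\downarrow$. The number of diagrams of type $\un'$ is
$$\nu(\un')=\sum_{\text{profiles}}\ \prod_{j=0}^d\binom{a_j+b_j}{a_j}.$$
We set $\nu_d=\nu(\un)$. We denote by $\nu'_d$ the maximum of $\nu(\un')$ over all $\un'$ such that $n'_j\leq n_j$ for every $j$ and $\sum_jn'_j=N-3$.
\end{Definition}

A diagram of type $\un$ has $r$ letters. We call it \textit{labelled} once these are put in bijection with $\{1,\dots,r\}$. A labelled diagram determines a placement $e$ and a \textit{start point} $(x,w)$ in the source of $\Phi^e$, as follows. Suppose that the letter labelled $i$ lies in the $j$-th word.
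\begin{itemize}
\item[-] Set $e(i)=j+1$ if the letter is $\uparrow$, and $e(i)=j$ if it is $\downarrow$.
\item[-] Set $w_{ij}=1$, and set the other weight of $i$ equal to zero.
\item[-] Let $x_i\in\{1,\dots,r\}$ be the position of the letter in the concatenation of all the words.
\end{itemize}
By (\ref{profile}) we have $m_j=a_j+b_j$. So $e$ is admissible, and the image $G^e$ of the start point under $\Phi^e$ depends only on $e$.

\begin{Proposition}\label{start}
If $e$ is admissible and $\Phi^e$ is dominant, then $G^e$ is a good value of $\Phi^e$, and its preimages are the start points of the labelled diagrams with placement $e$. Furthermore, summing over admissible placements,
$$\sum_e\delta_0(\Phi^e)=r!\,\nu_d,\qquad\sum_e\delta_1(\Phi^e)\leq(d+1)^3(r-1)!\,\nu'_d .$$
\end{Proposition}
\begin{proof}
By (\ref{int}) we have $\delta_0(\Phi^e)=\int\prod_jH_j^{m_j}$. This is the number of ways of filling, for each $j$, a list of $m_j$ slots with elements of $I_j$, so that every index is used once. Such fillings are exactly the labelled diagrams with placement $e$, which gives the first formula.

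The corresponding start points are distinct. At each of them the Jacobian of $\Phi^e$ is block diagonal. The $j$-th block has the columns $v_j(x_i)$, for $i\in I_j$, and the derivatives $v_j'(x_i)$, for $i$ in the $j$-th word. It is a confluent Vandermonde matrix of size $|I_j|+m_j=n_j$ with distinct nodes, so it is invertible. There is no other preimage. Indeed, at any preimage $G^e_j$ annihilates the multiples of $\prod_{i\in I_j}(x-x_i)$ by polynomials of degree less than $m_j$. Hence this product vanishes at the $m_j$ positions of the $j$-th word, so $x$ comes from a filling, and $x$ determines $w$.

Next, $\delta_1(\Phi^e)=\sum_jm_j\int f_1H_j^{m_j-1}\prod_{l\neq j}H_l^{m_l}$. The integral counts fillings by $2,\dots,r$ with one slot of row $j$ removed. These are labelled diagrams of the type obtained from $\un$ by subtracting $1$ in each of the rows $e(1)-1$, $e(1)$ and $j$. There are at most $(d+1)^2$ choices for $e(1)$ and $j$, and $m_j\leq d+1$.
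\end{proof}

\subsection{The degeneration}
For $G\in\C^N$ and $\varepsilon\neq 0$ let $G(\varepsilon)$ be the vector with rows $\varepsilon^{-\binom j2}G_j$. Given $e$, for an index $i$ with $e(i)=l$ substitute
\begin{equation}\label{subs}
y_i=\varepsilon^{1-l}\,\frac{w_{il}}{w_{i,l-1}},\qquad\lambda_i=\varepsilon^{-\binom l2}\,w_{il}\,y_i^{-l}.
\end{equation}
This is an invertible change of coordinates on the torus, and
$$\varepsilon^{\binom j2}\lambda_iy_i^j=\varepsilon^{(j-l)(j-l+1)/2}\,w_{il}^{\,j-l+1}\,w_{i,l-1}^{\,l-j}.$$
The exponent of $\varepsilon$ is zero for $j\in\{l-1,l\}$ and positive otherwise. Therefore the system $\Phi=G(\varepsilon)$ becomes
\begin{equation}\label{pert}
\Phi^e(x,w)+\varepsilon R^e(x,w,\varepsilon)=G,
\end{equation}
where each component of $R^e$ is a sum of at most $r$ monomials of degree $O(d^2)$ in $\varepsilon$, the $x_i$ and the $w_{ij}^{\pm1}$.

\begin{Lemma}\label{lower}
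We have $\delta_0(\Phi)\geq r!\,\nu_d$.
\end{Lemma}
\begin{proof}
For $G$ general the systems $\Phi^e=G$ have in total $r!\,\nu_d$ solutions, all nondegenerate and with nonzero weights. For small $\varepsilon$ they deform to nondegenerate solutions of (\ref{pert}). These give distinct solutions of $\Phi=G(\varepsilon)$, because $e(i)$ can be read off from the order of magnitude of $y_i$.
\end{proof}

\section{Degree bounds}\label{deg}
In this section we prove that the chain of scrolls also gives upper bounds.

\begin{thm}\label{upper}
For $\iota\in\{0,1\}$ we have $\delta_\iota(\Phi)\leq\sum_e\delta_\iota(\Phi^e)$, where $e$ runs over the admissible placements. In particular,
$$\delta_0(\Phi)=r!\,\nu_d,\qquad\delta_1(\Phi)\leq(d+1)^3(r-1)!\,\nu'_d .$$
\end{thm}

We may assume $\delta_\iota(\Phi)>0$. Set $M=N-\iota-1$. Let $A=\C[Y]\subset\C[X]$ be the algebra generated by the components of $\Phi$, graded by the degree in $\lambda$. Choose a basis of $\C(X)$ over $\C(Y)$ made of monomials in the $x_i$, $\lambda_i$ and $\lambda_iy_i$, and let $\cM\subset\C[X]$ be the free graded $A$-module that it generates. Then
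\begin{equation}\label{hilb}
\dim\cM_k=\delta_\iota(\Phi)\frac{k^M}{M!}+O(k^{M-1}).
\end{equation}

For $1\leq j\leq d$ let $\sigma_j\subset\mathbb{R}^2$ be the cone spanned by $(1,j-1)$ and $(1,j)$. Let $\omega$ and $\rho$ be the functions on $\bigcup_j\sigma_j$ that are linear on each $\sigma_j$ and satisfy $\omega(1,j)=j^2$ and $\rho(1,j)=n_j-1$. By (\ref{concave}) the function $\rho$ is superadditive. The function $\omega$ is subadditive, and it is additive on two vectors only if they lie in a common cone.

There is a constant $c$ such that every $P\in\cM$ has the following properties.
\begin{itemize}
\item[(a)] Each monomial $\prod_i\lambda_i^{\mu_i}y_i^{\beta_i}x_i^{\alpha_i}$ of $P$ satisfies $\beta_i\leq d\mu_i$ and $\alpha_i\leq\rho(\mu_i,\beta_i)+c$.
\item[(b)] For $i\neq i'$, the part of $P$ of degree $\mu$ in $(\lambda_i,\lambda_{i'})$ vanishes to order at least $\mu-c$ along
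$$W=\{\lambda_i+\lambda_{i'}=0,\ x_i=x_{i'},\ y_i=y_{i'}\}.$$
\end{itemize}
Indeed, the components of $\Phi$ have these properties with $c=0$, the finitely many basis elements have them for some $c$, and the constants add up under products.

Give the monomial in (a) the \textit{weight} $\sum_i\omega(\mu_i,\beta_i)$, and let $\ini(P)$ be the sum of the terms of $P$ of maximal weight. For a placement $e$, admissible or not, let $P^e$ be the sum of the terms of $\ini(P)$ with $(\mu_i,\beta_i)\in\sigma_{e(i)}$ for all $i$. Then $P^e$ is a polynomial in the $x_i$ and in the monomials $w_{ij}=\lambda_iy_i^j$ with $i\in I_j$. So we may regard it as a rational function on $E$.

\begin{Lemma}\label{poles}
If $P\in\cM_k$ then $P^e\in H^0(\PP(E),k\zeta+c\Delta)$.
\end{Lemma}
\begin{proof}
The function $P^e$ is homogeneous of degree $k$ on the fibers of $E$, and it is regular outside $\Delta$. At the general point of $\{x_i=\infty\}$ the fiber coordinates $w_{ij}$ must be replaced by $w_{ij}x_i^{n_j-1}$. So (a) says that the pole there has order at most $c$.

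Now consider $\{x_i=x_{i'}\}$, and let $S$ be the set of rows touched by both $i$ and $i'$. If $S$ is empty there is no pole. For $j\in S$ the fiber coordinates $w_{ij},w_{i'j}$ must be replaced by $w_{ij}+w_{i'j}$ and $(x_i-x_{i'})w_{ij}$. Hence it is enough to prove that the part of $P^e$ of degree $m$ in the variables $w_{ij},w_{i'j}$, with $j\in S$, vanishes to order at least $m-c$ along
$$W'=\{x_i=x_{i'},\ w_{ij}+w_{i'j}=0\text{ for }j\in S\}.$$

Split $P$ into parts on which the sum $(\mu,\beta)=(\mu_i,\beta_i)+(\mu_{i'},\beta_{i'})$ and all the other pairs $(\mu_l,\beta_l)$ are constant. The ideal of $W$ is homogeneous for this grading, so each part vanishes to order at least $\mu-c$ along $W$. Let $P'$ be a part which gives a nonzero contribution $Q$ to $P^e$. The monomials of $Q$ have maximal weight among those of $P'$.

Suppose first that $e(i)=e(i')$. In a monomial of $Q$ the two indices contribute $\omega(\mu,\beta)$ to the weight, which is the least possible value. So the same holds in every monomial of $P'$, and its two vectors lie in a common cone. Their sum lies in a common face of this cone and $\sigma_{e(i)}$, hence both vectors lie in $\sigma_{e(i)}$. Thus $Q=P'$ and $m=\mu$. Since $W$ and $W'$ agree on the torus, we are done.

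Suppose next that $e(i)=j$ and $e(i')=j+1$, so that $S=\{j\}$. Subtracting a linear function from $\omega$ shifts all the weights in $P'$ by the same amount, so we may assume $\omega(1,l)=(l-j)^2$. Set $\gamma_i=\beta_i-j\mu_i$, and define $\gamma_{i'}$ in the same way. Then $\omega(\mu_i,\beta_i)\geq|\gamma_i|$, with equality exactly on $\sigma_j\cup\sigma_{j+1}$.

Take a monomial of $Q$, and let $a$ and $b$ be its exponents in $w_{i,j-1}$ and $w_{i',j+1}$. It has $\gamma_i=-a$ and $\gamma_{i'}=b$. Therefore every monomial of $P'$ satisfies
$$\gamma_i+\gamma_{i'}=b-a,\qquad|\gamma_i|+|\gamma_{i'}|\leq\omega(\mu_i,\beta_i)+\omega(\mu_{i'},\beta_{i'})\leq a+b .$$
It follows that $-a\leq\gamma_i\leq b$, and that $\gamma_i=-a$ exactly for the monomials of $Q$. In particular $Q$ has degree $m=\mu-a-b$ in $w_{ij},w_{i'j}$. Up to a monomial in the other $\lambda_l,y_l$ we can write
$$P'=y_i^{-a}y_{i'}^b\,R(y_i/y_{i'}),\qquad Q=y_i^{-a}y_{i'}^b\,R(0),$$
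where $R(u)$ is a polynomial of degree at most $a+b$ with coefficients in $\C[w_{ij},w_{i'j},x]$. On the torus $W$ is cut out by $y_i/y_{i'}=1$ together with the equations of $W'$. Expand $R$ in powers of $u-1$. Each coefficient vanishes along $W'$ to order at least $\mu-c-(a+b)=m-c$. Hence so does $R(0)$.
\end{proof}

We recall three facts on the volume of a divisor $\zeta$ on a smooth projective variety of dimension $M$, see \cite[Section 2.2]{Laz04}. For any fixed divisor $\Delta'$ we have $h^0(k\zeta+\Delta')\leq(\vol(\zeta)+o(1))k^M/M!$. If $\zeta$ is nef then $\vol(\zeta)=\zeta^M$. If $\vol(\zeta)>0$ then a multiple of $\zeta$ is the sum of an ample and an effective divisor, so $\zeta$ is positive on all curves through a general point.

\begin{Lemma}\label{notbig}
If $e$ is not admissible then $\vol(\zeta)=0$.
\end{Lemma}
\begin{proof}
Set $k_l=|e^{-1}(l)|$, with $k_0=k_{d+1}=0$. Let $\iota_l=\iota$ if $e(1)=l$, and $\iota_l=0$ otherwise. Choose $j$ with $m_j<0$, that is $k_j+k_{j+1}\geq n_j+1$. By (\ref{concave}),
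$$(2k_j-\iota_j)+(2k_{j+1}-\iota_{j+1})\geq 2n_j+1>n_{j-1}+n_{j+1}.$$
Assume $2k_j-\iota_j>n_{j-1}$. The case $2k_{j+1}-\iota_{j+1}>n_{j+1}$ is symmetric. Then $j\geq 1$, and the subvariety $\cT'\subset\cT$ through a given point $x$ on which only the $x_i$ with $e(i)=j$ move has dimension
$$k_j-\iota_j>\max\{0,n_{j-1}-k_j\}\geq\max\{0,m_{j-1}\}.$$

Let $(u_l)_l$ be a nonzero vector in the fiber of $E$ at $x$. We extend it to a section of $E$ over a complete curve $\Gamma\subset\cT'$ through $x$. For $l\notin\{j-1,j\}$ the bundle $E_l$ is trivial on $\cT'$. If $m_l<0$ then (\ref{seq2}) splits, since $H^1(\cT,\cO(H_l))=0$, and so $E_l$ is globally generated. This takes care of all rows except $l=j-1$ when $m_{j-1}\geq 0$. In that case $u_{j-1}\in\C^{n_{j-1}}$ defines, by (\ref{seq1}), a section of a bundle of rank $m_{j-1}<\dim\cT'$ which vanishes at $x$. We choose $\Gamma$ inside its zero locus, where $u_{j-1}$ is a constant section of $E_{j-1}$.

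On the normalization of $\Gamma$ our section generates a line subbundle of $E$ of nonnegative degree. So every point of $\PP(E)$ lies on a curve on which $\zeta$ has degree at most zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
The span of the polynomials $\ini(P)$, for $P\in\cM_k$, has the same dimension as $\cM_k$. Each of their monomials belongs to at least one placement. By Lemma \ref{poles} this span therefore embeds in the direct sum, over all placements, of the spaces $H^0(\PP(E),k\zeta+c\Delta)$. Comparing with (\ref{hilb}), we see that $\delta_\iota(\Phi)$ is at most the sum of the volumes of the classes $\zeta$. These are computed by Lemma \ref{notbig} and (\ref{int}). The two formulas follow from Proposition \ref{start} and Lemma \ref{lower}.
\end{proof}

\section{Counting diagrams}\label{count}
We now compare $\nu'_d$ with $\nu_d$. We encode a profile of type $\un'$ by the numbers $q_j=2a_j+b_{j+1}$. They satisfy $0\leq q_j\leq n'_j$, $q_0=n_0'$, $q_d=0$, and
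\begin{equation}\label{cuts}
3a_j=2q_j+q_{j+1}-n'_{j+1},\qquad 3b_{j+1}=2n'_{j+1}-q_j-2q_{j+1}\qquad(0\leq j<d).
\end{equation}
In particular $q_j\equiv-(n'_{j+1}+\dots+n'_d)\pmod 3$. Conversely, a sequence with these end values and congruences comes from a profile as soon as the numbers in (\ref{cuts}) are nonnegative.

\begin{Lemma}\label{ref}
For $d\geq 5$ we have $\nu_d>0$. For large $d$ there is a profile $(a_j^*,b_j^*)$ of type $\un$ such that
\begin{itemize}
\item[-] $a_j^*,b_{j+1}^*\geq n_j/18-O(1)$ for $0\leq j<d$;
\item[-] $a_j^*,b_j^*=n_j/6+O(1)$ for $j\geq 3$.
\end{itemize}
\end{Lemma}
\begin{proof}
Set $q_0=n_0$, and define $q_j$ for $j\geq 1$ by the following table, whose last line comes from (\ref{cuts}):
$$\begin{array}{c|cccccc}
n_j&6k&6k+1&6k+2&6k+3&6k+4&6k+5\\ \hline
q_j&3k&3k&3k+2&3k&3k+3&3k+2\\
(a_j-k,\,b_{j+1}-k)&(0,0)&(0,0)&(1,0)&(0,0)&(1,1)&(1,0)
\end{array}$$
If $d\equiv 2,4\pmod 6$ lower $q_1$ by $3$. This changes $(a_1,b_2)$ by $(-2,1)$, and $a_1$ stays nonnegative since then $d\geq 8$. Now $b_1\in\{0,1\}$ and $a_0\geq 0$ in all cases, so we have a profile. For large $d$ replace $q_1$ by an integer $d/3+O(1)$ in the same class modulo $3$. Then $(a_0,b_1,a_1,b_2)=(\frac{4d}9,\frac d9,\frac d{18},\frac{2d}9)+O(1)$, and the other entries do not change.
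\end{proof}

\begin{Remark}\label{growth}
There are at most $(d+2)^d$ profiles of type $\un$, each with at most $2^r$ diagrams. The profile in Lemma \ref{ref} has $2^{r-O(d\log d)}$ diagrams. Hence $\log_2\nu_d=d^2/6+O(d\log d)$.
\end{Remark}

\begin{Proposition}\label{ratio}
We have $\nu'_d\leq d^{O(1)}\nu_d$.
\end{Proposition}
\begin{proof}
Since $\nu_d>0$ we may assume that $d$ is large. Fix $\un'$ as in the definition of $\nu'_d$. The congruence classes of the $q_j$ for $\un$ and for $\un'$ may differ in almost all rows, so we cannot afford to lose a constant factor in each row. We will push a profile of type $\un'$ slightly towards the profile $q^*$ of Lemma \ref{ref}, and then round it at random.

Let $K$ be a large integer constant, and $\theta_j=\min\{1,K/n_j\}$. In this proof the constants in $O(\cdot)$ do not depend on $K$, while those in $O_K(\cdot)$ may. Given a profile $q$ of type $\un'$, set $\tilde q_0=n_0$. For $j\geq 1$ round
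$$u_j=(1-\theta_j)q_j+\theta_jq_j^*$$
to one of the two neighboring integers congruent to $q_j^*$ modulo $3$. We do this independently for each $j$, and in such a way that the result $\tilde q_j$ has mean $u_j$. Define $\tilde a,\tilde b$ from $\tilde q$ and $\un$ by (\ref{cuts}). Since $|\theta_{j\pm1}-\theta_j|=O(\theta_j/n_j)$, we have
$$(\tilde a_j,\tilde b_{j+1})=(1-\theta_j)(a_j,b_{j+1})+\theta_j(a_j^*,b_{j+1}^*)+O(1).$$
If $n_j>K$ both entries are at least $K/18-O(1)>0$. If $n_j\leq K$ the pair is exactly $(a_j^*,b_{j+1}^*)$. So $\tilde q$ is always a profile of type $\un$, and each $a_j,b_j$ has changed by $O(K)$.

\smallskip
\textit{Step 1: for each profile $\tilde q$ we have $\sum_q\Pr[q\mapsto\tilde q]\leq d^{O_K(1)}$.}
The sum is at most the product over $j\geq 1$ of the sums $\sum_{q_j}\max\{0,1-|u_j-\tilde q_j|/3\}$, where $q_j$ runs over one class modulo $3$ in $[0,n_j]$. The factors with $n_j\leq 2K$ contribute $O_K(1)$. In the other factors $u_j/3$ runs in a progression of step $1-\theta_j\geq 1/2$. The two terms on either side of $\tilde q_j/3$ add up to $1+\theta_j$, the next two are at most $\theta_j$ each, and the rest vanish. Finally, $\prod_j(1+3\theta_j)\leq d^{O_K(1)}$.

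\smallskip
\textit{Step 2: with $\phi(a,b)=\log\big(\binom{a+b}a2^{-a-b}\big)$ we have}
\begin{equation}\label{gain}
\sum_j\EE\,\phi(\tilde a_j,\tilde b_j)\geq\sum_j\phi(a_j,b_j)-O_K(\log d).
\end{equation}
Call row $j$ \textit{ordinary} if $j\geq 3$, $n_j\geq K^2$, and $n'_l=n_l$ for $|l-j|\leq 1$. There are $O_K(1)$ other rows, and in each of them $\phi$ changes by $O_K(\log d)$. In an ordinary row write $n=n_j$, $\theta=K/n$, $z=(a,b)=(a_j,b_j)$ and $\tilde z=(\tilde a_j,\tilde b_j)$. Then
\begin{equation}\label{mean}
\EE\tilde z=(1-\theta)z+\left(\tfrac K6,\tfrac K6\right)+O(\theta),\qquad\tilde z=\EE\tilde z+O(1).
\end{equation}
The function $\psi(a,b)=(a+b)\log\frac{a+b}2-a\log a-b\log b$ is concave and homogeneous of degree one, hence superadditive, and it vanishes on the diagonal. By Pinsker's inequality and $2(a+b)\leq n$, we have $\psi(z)\leq-(a-b)^2/n$. Stirling's formula gives
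$$\phi=\psi-\tfrac12\log(1+\min\{a,b\})+O(1).$$
By (\ref{mean}) and superadditivity $\psi(\tilde z)\geq(1-\theta)\psi(z)-O(1)$. So in every ordinary row
\begin{equation}\label{crude}
\phi(\tilde z)-\phi(z)\geq K\frac{(a-b)^2}{n^2}-O(\log K).
\end{equation}
We distinguish three cases.
\begin{itemize}
\item[(i)] Suppose $|a-b|\geq n/20$. We call such a row \textit{lopsided}. By (\ref{crude}) it gains at least $K/400-O(\log K)$.
\item[(ii)] Suppose that the row is not lopsided and $\min\{a,b\}<n/20$. By (\ref{crude}) it loses at most $O(\log K)$. Here $a+b<3n/20$, so by (\ref{profile}) one of $a_{j-1},b_{j+1}$ exceeds $7n/20$. The two entries of the corresponding adjacent row add up to at most $(n+1)/2$, so that row is lopsided.
\item[(iii)] Suppose that the row is not lopsided and $\min\{a,b\}\geq n/20$. Within distance $O(K)$ of $z$ the first and second derivatives of $\psi$ are $O(1)$ and $O(1/n)$. So (\ref{mean}) gives
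$$\EE\psi(\tilde z)\geq\psi\left((1-\theta)z+\left(\tfrac K6,\tfrac K6\right)\right)-O_K(1/n)\geq\psi(z)-O_K(1/n).$$
In the same region $\phi=\psi+\frac12\log\frac{a+b}{2\pi ab}+O(1/n)$. Thus the row loses $O_K(1/n)$ in expectation.
\end{itemize}
Fix $K$ so large that the gain in (i) is at least twice the loss in (ii). Then all the losses in (ii) are paid for, except in the $O_K(1)$ rows next to a row which is not ordinary. The losses in (iii) add up to $O_K(\log d)$. This proves (\ref{gain}).

\smallskip
Let $W(q)$ be the number of diagrams with profile $q$. We have $\sum_j(a_j+b_j)=r-1$ and $\sum_j(\tilde a_j+\tilde b_j)=r$. So (\ref{gain}) and Jensen's inequality give $W(q)\leq d^{O_K(1)}\,\EE\,W(\tilde q)$. Summing over $q$ and using Step 1 we get $\nu(\un')\leq d^{O_K(1)}\nu_d$.
\end{proof}

\section{Following a random solution}\label{path}
Let $\Psi:\C^N\rightarrow\C^N$ be any dominant polynomial map with integer coefficients. We denote by $z$ and $F$ the coordinates on the source and the target, by $D$ the degree of $\Psi$, and by $J$ its Jacobian determinant.

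\begin{Definition}
For $g\in\Q(z)$ let $P_g\in\Z[F,T]$ be the irreducible polynomial with $P_g(\Psi(z),g(z))=0$. Let $k_g$ be its degree in $T$, and $\ell_g(F)$ its leading coefficient in $T$. The \textit{height} of $g$ is $\hgt(g)=\deg_F(P_g)/k_g$.
\end{Definition}

The characteristic polynomial of $g$ over $\C(F)$ is $(P_g/\ell_g)^{D/k_g}$. So $D\hgt(g)$ is the degree of $g$ on the curve lying over a general line. Counting poles on this curve, we see that $\hgt(1/g)=\hgt(g)$, and that a polynomial of degree $k$ in $g_1,\dots,g_m$ has height at most $k\sum_i\hgt(g_i)$.

\begin{Proposition}\label{heights}
For $\Psi=\Phi$ all the coordinates $\lambda_i,x_i,y_i$ have height $d^{O(1)}$. If $e$ is the placement of a uniformly random labelled diagram, then for $\Psi=\Phi^e$ the sum of the heights of the coordinates $x_i,w_{ij}$ has expectation $d^{O(1)}$.
\end{Proposition}
\begin{proof}
In both cases $\hgt(x_1)=\delta_1(\Psi)/\delta_0(\Psi)$. For $\Phi$ this is $d^{O(1)}$ by Theorem \ref{upper} and Proposition \ref{ratio}. The placement $e$ has probability $\delta_0(\Phi^e)/(r!\,\nu_d)$. So for $\Phi^e$ the expectation of $\hgt(x_1)$ is $d^{O(1)}$ by Propositions \ref{start} and \ref{ratio}. By symmetry the same holds for every $x_i$.

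The substitution $x\mapsto x+y$ preserves the span of the monomials $x^\alpha y^j$ with $\alpha<n_j$. It therefore changes $\Phi$ by a linear automorphism of the target, and $\hgt(x_i+y_i)=\hgt(x_i)$. This bounds $\hgt(y_i)$. Finally, Cramer's rule expresses the $\lambda_i$, respectively the $w_{ij}$, as quotients of polynomials of degree $d^{O(1)}$ in the remaining coordinates and in the components of $\Psi$, which have height one.
\end{proof}

For the rest of this section $s\geq 2$ is a given integer which bounds $N$, the degrees of the components of $\Psi$, their numbers of terms, the bit size of their coefficients, and the heights $\hgt(z_i)$. All implied constants are absolute. Note that $\hgt(J)\leq s^{O(1)}$. Set $\cG=\{z_1,\dots,z_N,1/J\}$.

\begin{Lemma}\label{size}
A value $F$ is good if and only if $\ell_g(F)\neq 0$ for all $g\in\cG$. If $F$ is good, $g$ is one of the functions $z_i^{\pm1},J^{\pm1}$, and $\ell_g(F)\neq 0$, then
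\begin{equation}\label{avg}
\frac1D\sum_{z\in\Psi^{-1}(F)}\log^+|g(z)|\leq s^{O(1)}(1+\log^+\|F\|)-\frac{\log|\ell_g(F)|}{k_g}.
\end{equation}
If moreover $F\in\Q(\sqrt{-1})^N$ has bit size at most $s$, the right hand side is at most $s^{O(1)}$.
\end{Lemma}
\begin{proof}
If $F$ is good, all the branches of $g\in\cG$ are holomorphic near $F$. So the coefficients of $P_g/\ell_g$ are regular at $F$. Since the coefficients of $P_g$ are coprime, $\ell_g(F)\neq 0$. Conversely, where these $\ell_g$ do not vanish the $z_i$ and $1/J$ are integral over the target, so $\Psi$ is finite and \'etale there.

We claim that $\log\|P_g\|_1\leq s^{O(1)}k_g$, where $\|\cdot\|_1$ is the sum of the absolute values of the coefficients. As $P_{1/g}$ and $P_g$ have the same coefficients, we may assume that $g$ is a polynomial. Let $k\leq s^{O(1)}k_g$ be the total degree of $P_g$, and $m=2(N+1)k$. Consider the linear map $Q\mapsto Q(\Psi,g)$ on the polynomials $Q(F,T)$ of degree less than $m$ in each variable. In the monomial bases its matrix has integer entries bounded by $H=\exp(s^{O(1)}m)$. Counting multiples of $P_g$, its kernel has dimension at least $(m-k)^{N+1}\geq m^{N+1}/2$. So the kernel is cut out by at most $m^{N+1}/2$ rows of the matrix. By Siegel's lemma \cite[Lemma 2.9.1]{BG06} it contains a nonzero integer polynomial $Q$ with coefficients bounded by $m^{N+1}H$. Now $P_g$ divides $Q$ in $\Z[F,T]$, so comparing Mahler measures \cite[Section 1.6]{BG06} gives $\|P_g\|_1\leq 2^{(N+1)m}\|Q\|_1$. This proves the claim.

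By Jensen's formula, the sum of $\log^+|\cdot|$ over the roots of $P_g(F,\cdot)$ is at most $\log\|P_g(F,\cdot)\|_1-\log|\ell_g(F)|$. Dividing by $k_g$ we get (\ref{avg}). For the last statement, if $m_0$ is a common denominator of $F$ then $m_0^{\deg\ell_g}\ell_g(F)$ is a nonzero Gaussian integer.
\end{proof}

\begin{Remark}\label{newton}
We use the Newton--Kantorovich theorem \cite{Or68} in the following form. Suppose that at some point the Newton step of a system has length at most $\alpha$, and the inverse of the Jacobian has norm at most $\beta$. Suppose that the Jacobian is $\gamma$-Lipschitz on the ball of radius $2\alpha$ around that point, and $\alpha\beta\gamma\leq 1/4$. Then Newton's method converges quadratically to a solution in this ball. These conditions can be certified in rational arithmetic.

Call $z$ \textit{$B$-tame}, for $B\geq 1$, if $\log|g(z)|\leq B$ for all $g\in\cG$. At such a point $\beta$ and $\gamma$ are at most $\exp(s^{O(1)}B)$, by Cramer's rule. Hence $\Psi$ is injective on a ball of radius $\exp(-s^{O(1)}B)$ around $z$. Let $z'$ and $F'$ be within $\exp(-s^CB)$ of $z$ and $\Psi(z)$, for a large constant $C$. Then Newton's method started at $z'$ computes $p$ bits of the solution of $\Psi=F'$ in that ball, in time $(sBp)^{O(1)}$.
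\end{Remark}

\begin{Proposition}\label{track}
Let $G,F\in\Q(\sqrt{-1})^N$ be good values of bit size at most $s$, and $1/s\leq\eta<1$. There is an algorithm with running time $(sp)^{O(1)}$, making one random choice $\theta$, with the following properties.
\begin{itemize}
\item[(i)] For each $\theta$ there are a subset $\Omega_\theta\subset\Psi^{-1}(G)$ and an injection $\pi_\theta:\Omega_\theta\rightarrow\Psi^{-1}(F)$ whose values are $s^{O(1)}$-tame.
\item[(ii)] From $s^{O(1)}$ bits of a point $z\in\Omega_\theta$ the algorithm computes $p$ bits of $\pi_\theta(z)$.
\item[(iii)] The expected cardinality of $\Omega_\theta$ is at least $(1-\eta)D$.
\end{itemize}
\end{Proposition}
\begin{proof}
Set $F(t)=(G+tF)/(1+t)$, so that $F(0)=G$ and $F(\infty)=F$. The pairs $(z,t)$ such that $F(t)$ is good and $\Psi(z)=F(t)$ form a smooth curve. Let $C$ be its smooth completion, which may be disconnected. The map $t:C\rightarrow\PP^1$ has degree $D$ and is unramified over $0$ and $\infty$. Restricting $P_g$ to the line, we see that each $g\in\cG$ has degree at most $D\hgt(g)\leq s^{O(1)}D$ on $C$. Let $\Sigma$ be the set of poles of these functions which lie over $t\neq-1$.

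\smallskip
\textit{Ramification.} Let $o\in C$ lie over $t(o)\neq-1,\infty$. Let $k_o$ be its ramification index, and $\mu_o\geq 0$ the largest order of pole of the $z_i$ at $o$. We claim that
\begin{equation}\label{ram}
k_o-1\leq\ord_oJ+2s^2\mu_o .
\end{equation}
Choose a local coordinate $u$ with $t=t(o)+u^{k_o}$. Write $\Psi(z)-\Psi(z')=A(z,z')(z-z')$, where $A$ is a matrix of polynomials of degree less than $s$ and $A(z,z)$ is the Jacobian matrix. If $\varrho\neq 1$ is a $k_o$-th root of unity, then $z(u)$ and $z(\varrho u)$ are distinct and have the same image. So the holomorphic function $(uu')^{s^2\mu_o}\det A(z(u),z(u'))$ is divisible by the $k_o-1$ linear forms $u'-\varrho u$. Setting $u'=u$ gives (\ref{ram}). It follows that $\Sigma$ contains all the ramification points over $t\neq-1$, and that
$$\sum_{o\in\Sigma}k_o\leq s^{O(1)}D .$$

\textit{Choice of the path.} Write $t=\exp(\tau)$. For an integer $\kappa$ and $0\leq\theta<\kappa$ consider the disjoint sectors $S_\theta=\{\theta/\kappa<\operatorname{Im}\tau<(\theta+1)/\kappa\}$, and choose $\theta$ uniformly. A connected component of $t^{-1}(S_\theta)$ which avoids $\Sigma$ maps isomorphically onto $S_\theta$. We call it a \textit{clean sheet}. Any other component has degree at most the sum of the $k_o$ over the points of $\Sigma$ that it contains, by the Riemann--Hurwitz formula. So for a suitable $\kappa=s^{O(1)}$ the expected number of clean sheets is at least $(1-\eta/3)D$. A clean sheet joins a point of $\Psi^{-1}(G)$ to a point of $\Psi^{-1}(F)$, and this defines an injection $\pi_\theta$.

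\smallskip
\textit{Size of the solutions.} By Lemma \ref{size} and Markov's inequality, after discarding at most $\eta D/3$ clean sheets we may assume that both ends are $s^{O(1)}$-tame. By Remark \ref{newton} there is $\tau_*=s^{O(1)}$ such that Newton's method handles the two parts $|\operatorname{Re}\tau|\geq\tau_*$ of the path.

For the middle part consider the function $\Lambda=\sum_{g\in\cG}\log^+|g|$, which is subharmonic on clean sheets. Let $m_0$ be a denominator of $G$. For $g\in\cG$ the function $(m_0(1+t))^{\deg\ell_g}\ell_g(F(t))$ is a polynomial in $t$ whose value at $0$ is a nonzero Gaussian integer. By Jensen's formula the mean of $\log|\ell_g(F(t))|$ on a circle $|t|=R$ is therefore at least $-(\log m_0+\log^+R)\deg\ell_g$. The mean of $\log^+\|F(t)\|$ on any such circle is at most $s^{O(1)}$. Integrating (\ref{avg}), we find that the integrals of $\Lambda$ over the parts $|\operatorname{Re}\tau|\leq\tau_*+1$ of all the clean sheets, with respect to area in $\tau$, add up to at most $s^{O(1)}D$.

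After discarding at most $\eta D/3$ further sheets, each of these integrals is at most $s^{O(1)}$. By the submean inequality there is $B=s^{O(1)}$ such that $\Lambda\leq B$ within distance $1/(4\kappa)$ of the segment
$$\operatorname{Im}\tau=(\theta+\tfrac12)/\kappa,\qquad|\operatorname{Re}\tau|\leq\tau_* .$$
The remaining sheets define $\Omega_\theta$, and (i) and (iii) hold.

\smallskip
\textit{The computation.} We move along this segment in steps of length at most $1/(8\kappa)$. At a point $\tau_0$ expand the sheet as $z=\sum_kc_ku^k$, where $u=4\kappa(\tau-\tau_0)$. By Cauchy's estimate the entries of $c_k$ are bounded by $\exp(B)$. For $k\geq 1$ the product of the Jacobian matrix at $c_0$ with $c_k$ is the coefficient of $u^k$ in
$$F(\exp\tau)-\Psi(c_0+\dots+c_{k-1}u^{k-1}).$$
In computing $c_1,\dots,c_m$ by this recursion, each step multiplies the error by at most $\exp(s^{O(1)}(B+\log m))$. So $(sm)^{O(1)}$ bits of $c_0$ and of working precision are enough to obtain $z$ at the next point with error $O(\exp(B)2^{-m})$ in each entry. For a suitable $m=s^{O(1)}$, Remark \ref{newton} then restores any polynomial precision. There are $O(\kappa\tau_*)=s^{O(1)}$ steps, which proves (ii).
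\end{proof}

\section{The decomposition algorithm}\label{alg}
We identify a form with its vector of coefficients in $\C^N$, discarding $F_{d,0}$ if $3\mid d$. Let $U_d$ be a dense open set of forms of rank $h(d)$ that are good values of $\Phi$. If $3\nmid d$ we also require that all the linear forms in the minimal decompositions involve $X_0$, which holds for general forms by a dimension count. In that case the fiber of $\Phi$ is the set of all ordered minimal decompositions.

The integer $s_1$, the number $\varepsilon$ and the working precision in the following algorithm are fixed in advance, in the proof below. A round is abandoned if it exceeds the polynomial time bound given by that proof.

\begin{Alg}\label{thealg}
\textbf{Input:} $F\in U_d$ with coefficients in $\Q(\sqrt{-1})$, a precision $p$, and $0<\eta\leq 1/20$.
\begin{itemize}
\item[-] Draw a labelled diagram of type $\un$ uniformly. Compute its placement $e$ and its start point, which lies over $G^e$.
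\item[-] Draw $G\in\{1,\dots,2^{s_1}\}^N$ uniformly.
\item[-] Apply Proposition \ref{track} to $\Phi^e$, going from $G^e$ to $G$.
\item[-] Starting from the result, solve (\ref{pert}) by Newton's method. Use (\ref{subs}) to get a solution of $\Phi=G(\varepsilon)$.
\item[-] Apply Proposition \ref{track} to $\Phi$, going from $G(\varepsilon)$ to $F$.
\item[-] Certify the result as in Remark \ref{newton}. If this fails, start a new round.
\item[-] Return the $\lambda_i$ and $L_i=X_0+x_iX_1+y_iX_2$. If $3\mid d$ add the term $(F_{d,0}-\sum_i\lambda_ix_i^d)X_1^d$.
\end{itemize}
\end{Alg}

\begin{proof}[Proof of Theorem \ref{main}]
The equation (\ref{profile}) and the binomial coefficient of row $j$ involve only the pairs $(a_{j-1},b_j)$ and $(a_j,b_{j+1})$. Each pair takes $O(d^2)$ values. So the number of ways of completing a diagram from a given pair can be computed by descending recursion on $j$, using integers with $d^{O(1)}$ bits. With these numbers we draw a uniform labelled diagram in expected polynomial time. We now list five events, each of probability at most $\eta$, outside of which a round succeeds.

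First, by Proposition \ref{heights} and Markov's inequality, the coordinates have height $(d/\eta)^{O(1)}$ for $\Phi^e$, except with probability $\eta$. The same bound always holds for $\Phi$.

Second, consider the polynomials $\ell_g$ for $g\in\cG$, for both maps, and for $g=1/w_{ij}$. Both maps have degree at most $(d+1)^N$ by B\'ezout's theorem, so the product of these polynomials has degree at most $(d+1)^N(d/\eta)^{O(1)}$. Choose $s_1=(d/\eta)^{O(1)}$ such that $\eta2^{s_1}$ exceeds this number. By the Schwartz--Zippel lemma, except with probability $\eta$, the value $G$ is good for $\Phi^e$, no $\ell_{1/w_{ij}}$ vanishes at $G$, and $G(\varepsilon)$ is good for $\Phi$. Note that $s_1$ does not depend on $\varepsilon$.

Third, given $e$, the start point is uniform in the fiber over the good value $G^e$, by Proposition \ref{start}. So the first application of Proposition \ref{track} fails with probability at most $\eta$.

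Fourth, by Lemma \ref{size} and Markov's inequality there is $B=(d/\eta)^{O(1)}$ such that, except with probability $\eta$, the resulting point $z=(x,w)$ is $B$-tame and satisfies $|w_{ij}|\geq\exp(-B)$. Then $R^e$ and its first two derivatives are bounded by $\exp(d^{O(1)}B)$ within distance $\exp(-B)/2$ of $z$. Take $\varepsilon=2^{-\lceil d^CB\rceil}$ with $C$ a large constant. By Remark \ref{newton}, Newton's method converges from $z$ to a solution of (\ref{pert}) within distance $\sqrt\varepsilon$ of $z$, while distinct $B$-tame points over $G$ are more than $2\sqrt\varepsilon$ apart. By (\ref{subs}) this solution satisfies
$$\log|y_i|=(e(i)-1)\log(1/\varepsilon)+O(B),$$
so $y$ determines $e$. Hence distinct pairs $(e,z)$ give distinct points of $\Phi^{-1}(G(\varepsilon))$.

Fifth, fix $G$ and the first random sector. The steps so far define an injection from the labelled diagrams on which they succeed to $\Phi^{-1}(G(\varepsilon))$. By Theorem \ref{upper} this fiber has exactly as many points as there are labelled diagrams, namely $D=r!\,\nu_d$. So each of its points is reached with probability at most $1/D$, and the second application of Proposition \ref{track} fails with probability at most $\eta$.

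In both applications of Proposition \ref{track} the parameter $s$ is polynomial in $d$, $1/\eta$ and the bit size of $F$. The final point is $s^{O(1)}$-tame, so with polynomial precision it passes the certification and gives all the required coefficients within $2^{-p}$. Thus a round takes polynomial time and succeeds with probability at least $1-5\eta\geq 3/4$. Only certified results are returned. This proves (i).

By injectivity again, each point of $\Phi^{-1}(F)$ is the result of a successful first round with probability at most $1/D$. Hence the output is within total variation distance $5\eta$ of the uniform distribution on $\Phi^{-1}(F)$. Rescaling $\eta$ gives (ii).

For (iii) take $\eta=1/20$. In each round replace $F$ by a uniformly random point $F'$ of a grid with $2^{s_1}$ points in each direction, so fine that all the coefficients of $F-F'$ are at most $2^{-p-1}$ in absolute value. As above, $F'$ is a good value of $\Phi$ except with probability $\eta$, and this is all that a round requires. The bit size of $F'$ is polynomial. Compute its decomposition with enough precision to make the residual at most $2^{-p-1}$, which by tameness takes polynomially many bits. Accept the result if it satisfies the inequality in (iii), which can be checked exactly. A round is accepted with probability at least $1-6\eta>1/2$.
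\end{proof}

\end{document}
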